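# The classification of all graph C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the C\*-algebras of arbitrary countable graphs are classified up to stable isomorphism by ordered reduced filtered K-theory, and that every isomorphism of invariants lifts. No unit, finiteness of the ideal lattice, or Condition (K) is assumed. This proves the Eilers–Restorff–Ruiz conjecture and both Abrams–Tomforde conjectures. We also characterize the unital graph C\*-algebras of real rank zero intrinsically, which proves the extension conjecture of Eilers, Gabe, Katsura, Ruiz and Tomforde.

## 1. Introduction

Graphs are countable, and the generators of $C^*(E)$ satisfy $s_e^*s_e=p_{r(e)}$ and $s_es_e^*\le p_{s(e)}$. We write $V(A)$ for the Murray–von Neumann monoid of $A$.

Let $\mathcal L(A)$ be the lattice of ideals of $A\otimes\mathbb K$ that are generated by projections. For a graph algebra these correspond to the gauge-invariant ideals. In real rank zero they are all the ideals. Call $I\in\mathcal L(A)$ *local* if $\mathcal L(A)$ has a largest element $I^-$ properly contained in $I$.

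The invariant $\operatorname{Inv}(A)$ consists of

1. the lattice $\mathcal L(A)$;
2. the preordered groups $K_0(I)$, $I\in\mathcal L(A)$, with the maps induced by inclusions;
3. for local $I$, the group $K_1(I/I^-)$ with the index map $K_1(I/I^-)\to K_0(I^-)$.

This is part of ordered filtered K-theory. For a graph algebra with $\mathcal L(A)$ finite, it is equivalent to ordered reduced filtered K-theory, because the groups and cones in (2) are recovered from those of the local ideals (see [ABK, §§6, 9]).

### Previous results

Arklint, Bentmann and Katsura [ABK] studied when reduced filtered K-theory classifies purely infinite graph algebras, and they asked for intrinsic characterizations of Cuntz–Krieger algebras and unital graph algebras.

Eilers, Restorff and Ruiz conjectured in 2009 that ordered filtered K-theory classifies graph algebras with finitely many ideals up to stable isomorphism (see [ERR]). Beyond the AF and simple cases, the best classification results cover:

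- Cuntz–Krieger algebras of real rank zero (Restorff [Re]);
- graph algebras with one nontrivial ideal (Eilers–Tomforde [ET]), and many with at most four primitive ideals [ERR];
- purely infinite graph algebras with finitely many ideals, using an $\operatorname{Ext}^2$-class as part of the invariant (Bentmann–Meyer [BM]);
- all unital graph algebras (Eilers–Restorff–Ruiz–Sørensen [ERRS1]).

The nonunital case is left open in [ERRS1], even for finitely many ideals. As for characterization, Bentmann [Be] extended the result of [ABK] to all Cuntz–Krieger algebras of real rank zero.

### New results

**Theorem A.** *Let $E,F$ be arbitrary countable graphs. Every isomorphism $\alpha\colon\operatorname{Inv}(C^*(E))\to\operatorname{Inv}(C^*(F))$ is induced by an isomorphism $C^*(E)\otimes\mathbb K\to C^*(F)\otimes\mathbb K$.*

In particular, the Eilers–Restorff–Ruiz conjecture holds. By Lemma 2.1, $\alpha$ determines an isomorphism $\alpha_V\colon V(C^*(E))\to V(C^*(F))$.

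**Theorem B.** *The isomorphism $\alpha$ is induced by an isomorphism $C^*(E)\to C^*(F)$ if and only if there is an $E^0\times F^0$ matrix over $V(C^*(F))$, with finitely many nonzero entries in each row and column, whose row sums are the $\alpha_V[p_v]$ and whose column sums are the $[p_{v'}]$.*

For unital algebras, this condition says that $\alpha$ preserves the class of the unit.

**Theorem C.** *If the Leavitt path algebras $L_{\mathbb C}(E)$ and $L_{\mathbb C}(F)$ are Morita equivalent, then so are $C^*(E)$ and $C^*(F)$. If they are isomorphic as rings, then $C^*(E)\cong C^*(F)$.*

These are the conjectures of Abrams and Tomforde [AT]. The unital case is in [ERRS1].

**Theorem D.** *A separable C\*-algebra $B$ is stably isomorphic to a unital graph algebra of real rank zero if and only if*

- *$B$ has real rank zero and finitely many ideals, and*
- *each simple subquotient is either elementary, or a UCT Kirchberg algebra with $K_0$ finitely generated, $K_1$ free, and $\operatorname{rank}K_1\le\operatorname{rank}K_0$.*

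*If such a $B$ is unital, it is itself a graph algebra.*

Thus there are no phantom unital graph algebras of real rank zero, as conjectured in [ERRS1, §1]. Conjecture 1.3 of [EGKRT] also follows; see the end of §6.

### Method

We use neither graph moves nor KK-theory to prove Theorem A. We return to Rørdam's approach to simple Cuntz–Krieger algebras [R1], which reduces uniqueness of homomorphisms to an approximate coboundary equation. Three points make it work in general.

First, the equation can be solved one strongly connected component at a time, whatever lies below that component. Second, it can be solved on components consisting of a single cycle, once homomorphisms are normalized on the corresponding circles. Third, the $K_1$-information that the invariant forgets is nilpotent on any finite set of components, so automorphisms can correct it.

## 2. Preliminaries

Call a graph *regular* if every vertex emits a finite, nonzero number of edges. The stabilization of any graph algebra is the algebra of a regular graph [DT, To]. **In §§2 and 4, $A=C^*(E)$ and $B=C^*(F)$ are stable and $E,F$ are regular.**

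For $X\subseteq E^0$, let $E_X$ be the induced subgraph, $H(X)$ the set of vertices reachable from $X$ (including $X$), and $I_X$ the ideal generated by $\{p_v:v\in X\}$. On the free abelian group $\mathbb Z^{(X)}$ define
$$\partial_Xv=v-\sum_{s(e)=v,\ r(e)\in X}r(e),\qquad \partial=\partial_{E^0}.$$
We use the following standard facts about regular graphs.

**(G1)** [BPRS, AMP] The map $H\mapsto I_H$ is a bijection from saturated hereditary sets onto $\mathcal L(C^*(E))$, and $C^*(E)/I_H=C^*(E_{E^0\setminus H})$. For any hereditary $H$, the algebra $C^*(E_H)$ is a full corner of $I_H$.

**(G2)** [AMP] The monoid $V(C^*(E))$ is generated by the $[p_v]$, has the refinement property, and is separative. For $I\in\mathcal L$, the group $K_0(I)$ is the Grothendieck group of $V(I)$. By separativity, two projections that generate $I$ and have the same class in $K_0(I)$ are equivalent.

**(G3)** [CET] We have $K_0(C^*(E))=\operatorname{coker}\partial$. There is an isomorphism $\chi\colon\ker\partial\to K_1(C^*(E))$, compatible with the corners and quotients in (G1), defined as follows. Let $R_v$ be the row $(s_e)_{s(e)=v}$. For $x\in\ker\partial$, the partial isometry
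$$\bigoplus_{x_v>0}R_v^{\oplus x_v}\oplus\bigoplus_{x_v<0}(R_v^*)^{\oplus|x_v|}$$
becomes a unitary in a corner after a permutation of summands, and $\chi(x)$ is its class. In particular, $K_1(I)\to K_1(C^*(E))$ is injective for $I\in\mathcal L$.

**Twists.** Let $\varphi$ be a homomorphism from $C^*(E)$ to any C\*-algebra, and let $u_v$ be unitaries in the corners of the $\varphi(p_v)$. Define the *twist* $\varphi^u$ by
$$\varphi^u(p_v)=\varphi(p_v),\qquad \varphi^u(s_e)=u_{s(e)}\varphi(s_e).$$
Since $\varphi^u(R_v)=u_v\varphi(R_v)$, we have
$$(\varphi^u)_*\chi(x)=\varphi_*\chi(x)+\sum_vx_v[u_v].\tag{2.1}$$

**Components.** A *component* is a class of mutually reachable vertices. We order components so that edges point downwards. A component $S$ is *trivial* if $E_S$ has no edges, *cyclic* if $E_S$ is a single cycle, and *branching* otherwise.

If $S$ is nontrivial, then $I_S$ is local, $I_S^-=I_{H(S)\setminus S}$, and $C^*(E_S)$ is a full corner of $I_S/I_S^-$. For any other local $I$, the graph of $I/I^-$ has no cycles, so $K_1(I/I^-)=0$.

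If $S$ is branching, each $v\in S$ has two first-return paths. Hence $p_v$ is properly infinite and $K_0(I_S)^+=K_0(I_S)$. If $S$ is cyclic, then $I_S/I_S^-\cong C(\mathbb T)\otimes\mathbb K$.

Thus the ideals of cyclic components are exactly the local $I$ with $K_1(I/I^-)\ne0$ and $K_0(I)^+\ne K_0(I)$. Every isomorphism of invariants preserves them.

For $a\in V(A)$, let $I_a$ be the ideal that $a$ generates.

**Lemma 2.1.** *Let $\alpha\colon\operatorname{Inv}(A)\to\operatorname{Inv}(B)$ be an isomorphism. For each $a\in V(A)$ there is a unique $\alpha_V(a)\in V(B)$ that generates $\alpha(I_a)$ and has class $\alpha[a]$ in $K_0(\alpha(I_a))$. The map $\alpha_V$ is additive, and by symmetry it is bijective.*

*Proof.* Uniqueness is separativity, and additivity follows from uniqueness. For existence put $I=I_a$. Represent the positive class $\alpha[a]$ by $b\in V(\alpha(I))$, and put $J=\alpha^{-1}(I_b)$. Then $[a]$ lies in the image of $K_0(J)\to K_0(I)$.

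Let $J_1$ be generated by $J$ and all $I_S\subseteq I$ with $S$ branching. We claim that $J_1=I$. Otherwise the graph of $I/J_1$ is nonempty and regular, it has no branching components, and the image of $a$ is full with $K_0$-class zero. By (G1)–(G3), applied to this graph, there are integer vectors $c,x$ with
$$0\ne c\ge0,\qquad c=\partial x,\qquad \operatorname{supp}x\subseteq H(\operatorname{supp}c).$$
Choose such a pair with $|\operatorname{supp}x|$ minimal. Let $S$ be maximal among the components meeting $\operatorname{supp}c$. Then $c|_S=\partial_S(x|_S)$.

If $S$ is cyclic, the coordinates of $\partial_S(x|_S)$ sum to zero, which is impossible. So $S=\{v\}$ is trivial and $x_v=c_v>0$. The pair $(c-c_v\partial v,\ x-c_vv)$ then contradicts minimality. This proves the claim.

Since $I$ is generated by one projection, $I=J+I_{S_1}+\dots+I_{S_n}$ for finitely many branching $S_i$. Each $\alpha(I_{S_i})$ is a compact element of $\mathcal L(B)$, so it is generated by one projection. All its $K_0$-classes are positive, so we can add a projection with the opposite class. This gives $z_i\in V(B)$ generating $\alpha(I_{S_i})$ and having class zero there. Take $\alpha_V(a)=b+\sum z_i$. ∎

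**Lemma 2.2.** *For each projection $p\in A$, every class in $K_1(pAp)$ is represented by a unitary in $pAp$.*

*Proof.* By (G2), $p$ is equivalent to a direct sum of vertex projections. Let $X$ be the set of vertices that occur. The given class is $\chi(x)$ with $x\in\ker\partial_{H(X)}$.

Let $S_1,\dots,S_n$ be the maximal components meeting $\operatorname{supp}x$. They are nontrivial, because $0\ne x|_{S_i}\in\ker\partial_{S_i}$. Choose $v_i\in S_i$ and paths from $X$ to the $v_i$. None of these paths extends another, so $p'=\sum p_{v_i}\precsim p$. It suffices to represent $\chi(x)$ in $p'Ap'$.

Let $t_i$ be the partial isometry of a first-return path at $v_i$. Put $q_i=p_{v_i}-t_it_i^*$ and $q=\sum q_i$, and let $J$ be the ideal generated by $q$. If $S_i$ is branching, then $p_{v_i}\precsim q_i$. If $S_i$ is cyclic, then $q_i$ generates $I_{S_i}^-$. Hence $p'(A/J)p'$ is a direct sum of copies of $C(\mathbb T)$, generated by the $t_i$ with $S_i$ cyclic.

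Write the image of $\chi(x)$ in this quotient as $\sum n_i[t_i]$, with $n_i=0$ for branching $S_i$. For large $m$, the partial isometry
$$Y=\sum_i t_i^{m+n_i}t_i^{*m}$$
lifts a unitary of this class. Its defect projections have classes $m[q]$ and $\sum(m+n_i)[q_i]$ in $V(J)$. These agree in $K_0(J)$, since the $K_1$-class lifts and so has index zero. As $q$ is full in $J$, they agree in $V(J)$ for large $m$. Hence $Y$ extends to a unitary $U\in p'Ap'$, and $\chi(x)-[U]$ comes from $K_1(J)$.

Finally, each class in $K_1(J)$ is represented in some $M_m(qAq)$, and $m[q]\le[p']$ for all $m$. ∎

## 3. Approximate coboundaries

Let $\lambda$ be a possibly nonunital endomorphism of a unital C\*-algebra $P$. It induces an endomorphism $\tilde\lambda(w)=1+\lambda(w-1)$ of the unitary group. For a unitary $u$ with $[u]=0$ in $K_1(P)$, put
$$\Phi(w)=u\tilde\lambda(w),\qquad u_{(k)}=u\,\tilde\lambda(u)\cdots\tilde\lambda^{k-1}(u).$$
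Then $\Phi^k(w)=u_{(k)}\tilde\lambda^k(w)$.

An *$\varepsilon$-solution for $u$* is a unitary $w$ with $[w]=0$ and $\|w-\Phi(w)\|\le\varepsilon$. Since $u\tilde\lambda(u_{(k)})=u_{(k)}\tilde\lambda^k(u)$,
$$w\text{ an $\varepsilon$-solution for }\tilde\lambda^k(u)\ \Longrightarrow\ u_{(k)}w\text{ an $\varepsilon$-solution for }u.\tag{3.1}$$

### Tools

Write $a\approx_\delta b$ if $\|WaW^*-b\|\le\delta$ for some unitary $W$ homotopic to $1$. Let $C_k$ be the cyclic permutation matrix of size $k$. Comparing eigenvalues gives
$$1\oplus C_k\approx_{2\pi/k}C_{k+1}.\tag{3.2}$$

We also use Berg's technique. Let $T\delta_j=\delta_{j+1}$ be the shift on $\ell^2(\mathbb N_0)$. For $n>k$ put
$$\xi_j=\sin\tfrac{\pi j}{2k}\,\delta_j+\cos\tfrac{\pi j}{2k}\,\delta_{n+j}\quad(0\le j\le k),\qquad \xi_j=\delta_j\quad(k\le j\le n).$$
Then $\xi_0,\dots,\xi_{n-1}$ are orthonormal and $\xi_n=\xi_0$. Rotating through $\pi/2k$ in each plane $\operatorname{span}(\delta_j,\delta_{n+j})$, $1\le j\le k$, gives a unitary $y$ with
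$$\|y-1\|\le\pi/2k,\qquad yT\xi_{j-1}=\xi_j\quad(1\le j\le n).\tag{3.3}$$

Part (a) of the next lemma is the familiar argument bounding exponential length in stable algebras, as used by Phillips.

**Lemma 3.1.**

*(a) If $U$ is a unitary with $[U]=0$, then for all large $M$ the unitary $U\oplus1_M$ is joined to $1$ by a unitary path of length at most $3\pi$.*

*(b) Let $\Psi$ be a $1$-Lipschitz self-map of a unitary group. Suppose $\Psi^k(1)$ is joined to $1$ by a path of length at most $c$. Then there are unitaries $w_j$, $j\in\mathbb Z/k$, with $\|w_{j+1}-\Psi(w_j)\|\le c/k$ and $w_j$ homotopic to $\Psi^j(1)$.*

*Proof.* (a) The Whitehead path from $a\oplus b$ to $ab\oplus1$ has length at most $\pi$. After adding an identity summand, choose unitaries $U=U_0,U_1,\dots,U_t=1$ with consecutive distances less than $1$. Pass from $U_0\oplus1$ to $U_0\oplus\bigoplus_{j=1}^t(U_j^*\oplus U_j)$, then to the nearby unitary $\bigoplus_{j=0}^{t-1}(U_j\oplus U_j^*)\oplus1$, then to $1$. Each step has length at most $\pi$.

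(b) Choose points $a_0=\Psi^k(1),a_1,\dots,a_k=1$ on the path, with consecutive distances at most $c/k$. Put $w_j=\Psi^j(a_j)$, and note that $w_k=w_0$. ∎

### A single cycle

**Lemma 3.2.** *Let $D$ be a unital C\*-algebra, $P=(\mathbb K\otimes D)^\sim$, and $\lambda(x)=TxT^*$. Every unitary $u\in1+\mathbb K\otimes D$ with $[u]=0$ has an $\varepsilon$-solution for every $\varepsilon>0$.*

*Proof.* We first prove a stable uniqueness statement. Let $U$ be a unitary homotopic to $1$ in a unital C\*-algebra, and let $\delta>0$. Then $U\oplus Z\approx_\delta1\oplus Z$ for some scalar unitary matrix $Z$.

Fix $m>10\pi/\delta$. By Lemma 3.1(a), choose $U'=U\oplus1_M$ such that $U'^m$ and $U'^{m+1}$ are joined to $1$ by paths of length at most $3\pi$. For $l\in\{m,m+1\}$, apply Lemma 3.1(b) to $\Psi(w)=U'w$ with period $l$. Conjugation by $\operatorname{diag}(w_j)$ gives $C_l\otimes1\approx_{3\pi/l}C_l\otimes U'$. With (3.2) we obtain
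$$U'\oplus(C_m\otimes1)\approx(1\oplus C_m)\otimes U'\approx C_{m+1}\otimes U'\approx C_{m+1}\otimes1\approx1\oplus(C_m\otimes1).$$
The total error is at most $10\pi/m$, which proves the statement.

Now let $u$ be given. After a small perturbation, $u=u^0\oplus1$ with $u^0$ homotopic to $1$ in some $M_\ell(D)$. Fix $\delta>0$, choose $k$ with $\pi/2k+\sqrt{2/k}<\delta$, and put $n=k+\ell$. By (3.1) we may replace $u$ by $\tilde\lambda^k(u)$, which is the identity outside the coordinates $k,\dots,n-1$.

Let $X_0\colon\mathbb C^n\to\ell^2$ send the basis to $\xi_0,\dots,\xi_{n-1}$. Then $\|TX_0-X_0C_n\|\le\pi/2k$, and
$$u=1+X_0(\hat u-1)X_0^*,\qquad \hat u=1_k\oplus u^0\in M_n(D).$$
Apply stable uniqueness to $C_n$ and to $\hat uC_n$, and take the direct sum of the two scalar matrices. We get a scalar unitary $Z$ and a unitary $W$ homotopic to $1$ such that, with $Y=C_n\oplus Z$,
$$\|WYW^*-(\hat u\oplus1)Y\|\le\delta.$$

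Choose an orthonormal eigenbasis of $Z$. Send a basis vector with eigenvalue $\zeta$ to $k^{-1/2}\sum_{j=a}^{a+k-1}\zeta^{-j}\delta_j$, using disjoint intervals $[a,a+k]$ beyond $n+k$. This extends $X_0$ to an isometry $X$ with $\|TX-XY\|<\delta$.

Put $w=1+X(W-1)X^*$. Then $[w]=0$, and $u\tilde\lambda(w)$ is within $4\delta$ of
$$1+X\big((\hat u\oplus1)YWY^*-1\big)X^*,$$
which is within $\delta$ of $w$. ∎

### Branching components

Let $G$ be a finite graph whose adjacency matrix $\mathsf A$ is primitive, with Perron eigenvalue $\rho>1$. Let
$$\mathcal F_N=\bigoplus_{v,v'}M_{\mathsf A^N(v,v')},$$
with matrix units $e_{\mu,\nu}$ indexed by paths of length $N$ with the same source and the same range. Embed $\mathcal F_N$ in $\mathcal F_{N+1}$ by $e_{\mu,\nu}=\sum_ae_{\mu a,\nu a}$, summing over edges $a$. On $\mathcal F=\bigcup_N\mathcal F_N$ define the unital endomorphism $\sigma(e_{\mu,\nu})=\sum_ae_{a\mu,a\nu}$.

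Rokhlin properties of such shifts go back to Bratteli, Kishimoto, Rørdam and Størmer. We prove the version we need by Kishimoto's method [Ki].

**Lemma 3.3.** *For each $k\ge2$ there are projections $e_i\in\mathcal F$, $i\in\mathbb Z/k\sqcup\mathbb Z/(k+1)$, with sum $1$, and a unitary $y\in\mathcal F$, such that $\|y-1\|\le4\pi/k$ and $y\sigma(e_i)y^*=e_{i+1}$.*

*Proof.* Put $n=k(k+2)$ and $L=n+k+1$.

*Step 1: a long tower.* We find a projection $b\sim\sigma(b)$ such that $b,\sigma(b),\dots,\sigma^{L-1}(b)$ are orthogonal and $[1]\le(L+1)[b]$.

The Parry measure $\mathbf m$ on the two-sided edge shift of $G$ is ergodic and nonatomic. Apply Rokhlin's lemma, approximate the base by a clopen set, and remove overlaps. This gives a clopen set $C$ with $L$ disjoint consecutive translates and $\mathbf m(C)>\beta>1/(L+1)$ for some $\beta$. Say $C$ depends on $\ell$ consecutive coordinates.

For $N=2m+\ell$, let $b'\in\mathcal F_N$ be the diagonal projection onto the paths whose middle $\ell$ edges lie in $C$. By Perron–Frobenius, its rank in block $(v,v')$, divided by $\mathsf A^N(v,v')$, tends to $\mathbf m(C)$ as $m\to\infty$. For the matrix $R=\lfloor\beta\rho^{m+\ell}\rfloor\mathsf A^m$, the corresponding ratios tend to $\beta$.

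So for large $m$ there is a projection $b\le b'$ with rank matrix $R$, and $(L+1)R\ge\mathsf A^N$. In $\mathcal F_{N+1}$, the projections $b$ and $\sigma(b)$ have rank matrices $R\mathsf A$ and $\mathsf AR$. These are equal, so $b\sim\sigma(b)$.

*Step 2: closing the tower.* A partial isometry from $b$ to $\sigma(b)$ and its shifts generate matrix units $(b_{ij})_{0\le i,j<L}$ with $\sigma(b_{ij})=b_{i+1,j+1}$ for $i,j\le L-2$. Apply (3.3) in this copy of $M_L$. We get a unitary $y_1$ with $\|y_1-1\|\le\pi/2k$ such that $\sigma_1=\operatorname{Ad}y_1\circ\sigma$ cyclically permutes $n$ orthogonal projections, each equivalent to $b$.

Summing these over residue classes modulo $k$ gives projections $g_j$, $j\in\mathbb Z/k$, with $\sigma_1(g_j)=g_{j+1}$. The remainder $f=1-\sum g_j$ is fixed by $\sigma_1$, and
$$[f]\le(L+1-n)[b]=(k+2)[b]=[g_0].$$
If $f=0$ we are done, taking the second tower to be zero.

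*Step 3: absorbing the remainder.* Choose $x$ with $x^*x=f$ and $xx^*\le g_0$. The element $\sigma_1^k(x)$ has the same two properties. By finite dimensionality there is a unitary $z\in g_0\mathcal Fg_0$ with $\sigma_1^k(x)=z^kx$ and $\|z-g_0\|\le\pi/k$. Put
$$x_j=\sigma_1^j(z^{k-j}x),\qquad y_2=f+\sum_{j=1}^k\sigma_1^j(z^*),\qquad \sigma_2=\operatorname{Ad}y_2\circ\sigma_1.$$
Then $x_k=x_0$, $\sigma_2(x_{j-1})=x_j$, and $\|y_2-1\|\le\pi/k$.

The projections $g_j-x_jx_j^*$ form a cyclic tower of height $k$ for $\sigma_2$. Their complement is the unit of the copy of $M_{k+1}$ generated by the $x_j$, on which $\sigma_2=\operatorname{Ad}(1\oplus C_k)$. By (3.2), perturbing by a unitary $y_3$ with $\|y_3-1\|\le2\pi/k$ splits this unit into a cyclic tower of height $k+1$. Take $y=y_3y_2y_1$. ∎

**Lemma 3.4.** *In any C\*-algebra $D$, let $(p_v)_{v\in G^0}$ be orthogonal projections. Let $(s_e)_{e\in G^1}$ be partial isometries with orthogonal ranges such that $s_e^*s_e=p_{r(e)}$ and $s_es_e^*\le p_{s(e)}$. Put $P=\bigoplus_vp_vDp_v$ and $\lambda(x)=\sum_es_exs_e^*$. Every unitary $u\in P$ with $[u]=0$ has an $\varepsilon$-solution for every $\varepsilon>0$.*

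*Proof.* Choose $n$ such that all entries of $\mathsf A^n$ are at least $2$. In particular each $p_v$ is properly infinite.

We claim that $\tilde\lambda^n(x)$ is joined to $1$ by a path of length at most $5\pi$ whenever $x=(x_v)$ is a unitary with $[x]=0$. Apart from an identity summand, $\tilde\lambda^n(x)$ is an orthogonal sum of blocks $x_v\oplus x_v$ and $x_v\oplus x_v\oplus x_v$, each lying in a copy of a matrix algebra over $p_vDp_v$ inside $P$. Whitehead paths of length at most $2\pi$ move these to $x_v^2\oplus1$ and $x_v^3\oplus1\oplus1$. By proper infiniteness, one identity summand contains arbitrarily many orthogonal copies of $p_v$. So Lemma 3.1(a) proves the claim.

Replacing $u$ by $\tilde\lambda^n(u)$, as (3.1) allows, we may therefore assume that every $u_{(l)}$ is joined to $1$ by a path of length at most $5\pi$. Fix $k$. Lemma 3.1(b) gives unitaries $w_i$, $i\in\mathbb Z/k\sqcup\mathbb Z/(k+1)$, with $[w_i]=0$ and $\|w_{i+1}-\Phi(w_i)\|\le5\pi/k$.

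Take $e_i,y$ from Lemma 3.3, and choose $N$ with $e_i,\sigma(e_i),y\in\mathcal F_N$. The formula
$$\Theta(e_{\mu,\nu}\otimes x)=s_\mu xs_\nu^*$$
defines a homomorphism $\Theta\colon\mathcal F_N\otimes P\to P$. It satisfies $\Theta(1\otimes x)=\lambda^N(x)$. Expanding in paths of length $N+1$ shows that $\lambda\Theta(a\otimes x)=\Theta(\sigma(a)\otimes\lambda(x))$ whenever $a,\sigma(a)\in\mathcal F_N$.

Put $w=1+\Theta(\sum_ie_i\otimes w_i-1)$. Then $[w]=0$ and
$$\tilde\lambda^N(u)\,\tilde\lambda(w)=1+\Theta\Big(\sum_i\sigma(e_i)\otimes\Phi(w_i)-1\Big).$$
The right side is within $2\|y-1\|+5\pi/k\le13\pi/k$ of $w$. Now apply (3.1). ∎

## 4. Proof of Theorem A

Fix an isomorphism $\alpha\colon\operatorname{Inv}(A)\to\operatorname{Inv}(B)$. A homomorphism $\varphi\colon A\to B$ *induces* $\alpha$ if $\varphi(I)$ generates $\alpha(I)$ for all $I\in\mathcal L(A)$ and the resulting maps on K-groups are those of $\alpha$. In that case $V(\varphi)=\alpha_V$.

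For each cyclic component $S$, fix a vertex $v_S\in S$, and let $t_S$ be the partial isometry of the cycle at $v_S$. The algebra $I_S/I_S^-\cong C(\mathbb T)\otimes\mathbb K$ has a unique central unitary multiplier $z_S$ with $z_Sp_{v_S}=t_S$. Let $S'$ be the cyclic component of $F$ with $I_{S'}=\alpha(I_S)$.

Call $\varphi$ an **$\alpha$-map** if it induces $\alpha$ and, for each cyclic $S$, the induced map $\varphi_S\colon I_S/I_S^-\to I_{S'}/I_{S'}^-$ satisfies
$$\varphi_S(z_Sa)=z_{S'}^{\pm1}\varphi_S(a)\quad\text{for all }a.\tag{4.1}$$
It suffices to check (4.1) on the full projection $p_{v_S}$. The sign is determined by $\alpha$ on $K_1$.

The $\alpha$-maps are closed under point-norm limits and under conjugation by unitary multipliers. The notion is also compatible with composition and with inversion of isomorphisms.

**Proposition 4.1 (existence).** *There is a homomorphism inducing $\alpha$. Any such homomorphism can be twisted into an $\alpha$-map by unitaries homotopic to $1$.*

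*Proof.* Since $B$ is stable, it contains orthogonal projections with classes $\alpha_V[p_v]$. The relations $[p_v]=\sum_{s(e)=v}[p_{r(e)}]$ let us complete them to a Cuntz–Krieger $E$-family. This gives $\varphi$ with $V(\varphi)=\alpha_V$. So $\varphi$ induces the lattice and $K_0$ parts of $\alpha$.

Let $S$ be a nontrivial component and put $I'=\alpha(I_S)$. Both $\alpha$ and $\varphi$ give maps $\ker\partial_S\cong K_1(I_S/I_S^-)\to K_1(I'/I'^-)$, and both commute with the index maps. Their difference therefore takes values in the image of $K_1(I')$.

The subgroup $\ker\partial_S$ is a free direct summand of $\mathbb Z^{(S)}$. Hence the difference lifts and extends to a homomorphism $g\colon\mathbb Z^{(S)}\to K_1(I')$. For $v\in S$ the projection $\varphi(p_v)$ is full in $I'$, so Lemma 2.2 gives a unitary $u_v$ in its corner with $[u_v]=g(v)$. Do this for all nontrivial $S$, and take $u_v=\varphi(p_v)$ elsewhere. By (2.1), applied to each $E_S$, the twist $\varphi^u$ induces $\alpha$.

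Now let $\varphi$ induce $\alpha$, and let $S$ be cyclic. The map $\varphi_S$ is an order isomorphism on $K_0$, so $\varphi_S(p_{v_S})$ has rank one. Its corner is a copy of $C(\mathbb T)$ generated by $z_{S'}$. As $\varphi_S$ is also an isomorphism on $K_1$, we have $\varphi_S(t_S)=z_{S'}^{\pm1}e^{ih}$ in this corner, with $h$ self-adjoint.

Lift $h$ to a self-adjoint $\tilde h$ in the corner of $\varphi(p_{v_S})$. Twisting at the vertex $v_S$ by $e^{-i\tilde h}$ gives (4.1). These twists can be made simultaneously for all cyclic $S$. ∎

**Proposition 4.2 (uniqueness).** *Let $\theta=\mathrm{id}^u\colon A\to A$ be an $\mathrm{id}$-map with $[u_v]=0$ in $K_1(p_vAp_v)$ for all $v$. Then $\theta$ is approximately inner.*

*Proof.* Fix $\varepsilon>0$ and a finite set $X\subseteq E^0$. Enlarge $X$ so that, for each component $S$ meeting $X$, the graph $E_{S\cap X}$ is strongly connected and of the same type as $S$.

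Put $w_v=p_v$ for $v\notin X$. For $v\in X$ we shall find unitaries $w_v\in p_vAp_v$ with $[w_v]=0$ and
$$\Big\|w_v-u_v\sum_{s(e)=v}s_ew_{r(e)}s_e^*\Big\|\le\varepsilon.\tag{4.2}$$
This suffices. Indeed, $w=1+\sum_v(w_v-p_v)$ commutes with every $p_v$, and $\|ws_ew^*-\theta(s_e)\|\le\varepsilon$ whenever $s(e)\in X$.

We treat the finitely many sets $Y=S\cap X$ from the bottom upwards. Thus $w_{r(e)}$ is already defined for every edge $e$ leaving $Y$. Put
$$P=\bigoplus_{v\in Y}p_vAp_v,\qquad \lambda(x)=\sum_{e\in E_Y^1}s_exs_e^*,$$
and define a unitary $\bar u\in P$ by
$$\bar u_v=u_v\Big(p_v+\sum_{s(e)=v,\ r(e)\notin Y}s_e(w_{r(e)}-p_{r(e)})s_e^*\Big).$$
Then $[\bar u]=0$, and (4.2) on $Y$ asks exactly for an $\varepsilon$-solution for $\bar u$. If $S$ is trivial, then $\lambda=0$ and we take $w=\bar u$.

Otherwise let $m$ be the period of $E_Y$. Decompose $P=\bigoplus_{i\in\mathbb Z/m}P^i$ according to the periodic classes of vertices. The $i$th coordinate of $\Phi(w)=\bar u\tilde\lambda(w)$ depends only on the coordinate $w^{i+1}$. Given $w^0$, we can define $w^{m-1},\dots,w^1$ successively so that their equations hold exactly. It remains to find an $\varepsilon$-solution for the $P^0$-coordinate $U$ of $\bar u_{(m)}$, with respect to $\lambda^m|_{P^0}$.

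If $S$ is branching, the paths of length $m$ in $E_Y$ starting in class $0$ form a primitive graph with Perron eigenvalue greater than $1$. Lemma 3.4 applies.

If $S$ is cyclic, take class $0$ to be $\{v_S\}$, and write $p=p_{v_S}$, $t=t_S$, $q=p-tt^*$. Then $P^0=pAp$, $\lambda^m(x)=txt^*$, and $Ut=\theta(t)$. By (4.1), $U\in p+J$, where $J=pI_S^-p$. By the injectivity in (G3), $[U]=0$ in $K_1(J)$.

The ideal $J$ is the closed span of the $s_\mu s_\nu^*$ with $\mu,\nu$ starting at $v_S$ and ending outside $S$. So $(p-t^nt^{*n})_n$ is an approximate unit for $J$. If $q=0$, then $U=p$ and there is nothing to prove. Otherwise the matrix units $t^iqt^{*j}$ identify $J$ with $\mathbb K\otimes qAq$ and $t$ with the shift. Lemma 3.2 applies. ∎

**Proposition 4.3.** *Every $\mathrm{id}$-map $\theta\colon A\to A$ is a point-norm limit of automorphisms that are $\mathrm{id}$-maps.*

*Proof.* Since $V(\theta)=\mathrm{id}$, there are partial isometries $y_v$ from $\theta(p_v)$ to $p_v$. Define $\theta'(p_v)=p_v$ and $\theta'(s_e)=y_{s(e)}\theta(s_e)y_{r(e)}^*$. As $A$ is stable, each finite sum of the $y_v$ extends to a unitary multiplier. So each of $\theta,\theta'$ is a limit of unitary conjugates of the other. We may thus assume that $\theta$ fixes all $p_v$. Then $\theta=\mathrm{id}^u$ with $u_v=\sum_{s(e)=v}\theta(s_e)s_e^*$.

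To any twist $\mathrm{id}^u$ associate the endomorphism $N$ of $\mathbb Z^{(E^0)}$ given by
$$Nv=\chi^{-1}[u_v]\in\ker\partial_{H(v)}.$$
It is block triangular for the order on components. Its diagonal block $N_S$ maps $\mathbb Z^{(S)}$ into $\ker\partial_S$, which is zero for trivial $S$. Formula (2.1) has two consequences.

(i) The twist induces the identity on $\operatorname{Inv}(A)$ if and only if each $N_S$ vanishes on $\ker\partial_S$. In that case $N_S^2=0$.

(ii) The composite $\mathrm{id}^u\circ\mathrm{id}^{u'}$ is the twist by the unitaries $\mathrm{id}^u(u'_v)u_v$. Its endomorphism $N''$ satisfies $1+N''=(1+N)(1+N')$.

Let $Q$ be a finite union of components. Let $\theta_Q$ be the twist that uses $u_v$ for $v\in Q$ and $p_v$ elsewhere. It is an $\mathrm{id}$-map, and $\theta_Q\to\theta$ as $Q$ increases. So it suffices to treat $\theta_Q$.

The endomorphism $N$ of $\theta_Q$ is nilpotent: it vanishes off finitely many components, it is triangular, and its diagonal blocks have square zero. Put
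$$N'=(1+N)^{-1}-1=\sum_{j\ge1}(-N)^j.$$
Then $N'v\in\ker\partial_{H(v)}$ and $N'_S=-N_S$. By Lemma 2.2, $N'$ is realized by a twist $\eta$. By (i) and Proposition 4.1, we may take $\eta$ to be an $\mathrm{id}$-map.

By (ii) and Proposition 4.2, both $\theta_Q\eta$ and $\eta\theta_Q$ are approximately inner. Elliott's intertwining theorem [R2, Corollary 2.3.4] shows that $\theta_Q$ is approximately unitarily equivalent to an automorphism. This automorphism and its unitary conjugates are $\mathrm{id}$-maps. ∎

**Theorem 4.4.** *Every $\alpha$-map $\varphi\colon A\to B$ is a point-norm limit of isomorphisms that are $\alpha$-maps.*

*Proof.* Choose an $\alpha^{-1}$-map $\psi$ by Proposition 4.1. Fix $\varepsilon>0$ and a finite set $X_1\subseteq A$, and put $\varphi_1=\varphi$.

Suppose an $\alpha$-map $\varphi_n$ and a finite set $X_n$ are given. Proposition 4.3, applied to $\psi\varphi_n$, gives an automorphism $\gamma$ such that $\psi_n=\gamma^{-1}\psi$ is an $\alpha^{-1}$-map with
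$$\|\psi_n\varphi_n(a)-a\|<2^{-n}\varepsilon\qquad(a\in X_n).$$
Choose a finite set $Y_n\supseteq\varphi_n(X_n)$. In the same way we find an $\alpha$-map $\varphi_{n+1}$ with
$$\|\varphi_{n+1}\psi_n(b)-b\|<2^{-n}\varepsilon\qquad(b\in Y_n).$$
Then choose a finite set $X_{n+1}\supseteq\psi_n(Y_n)$. Arrange that both sequences of sets increase and have dense union.

We have $\|\varphi_{n+1}(a)-\varphi_n(a)\|<2^{1-n}\varepsilon$ on $X_n$, and similarly for $\psi_n$ on $Y_n$. So the two sequences converge to mutually inverse homomorphisms. The limit of $(\varphi_n)$ is an $\alpha$-map within $2\varepsilon$ of $\varphi$ on $X_1$. ∎

Proposition 4.1 and Theorem 4.4 prove **Theorem A**.

## 5. Proofs of Theorems B and C

Here $E,F$ are arbitrary countable graphs.

We start with an observation. Suppose that two sequences of orthogonal idempotents, in a ring whose monoid $V$ has refinement, have cofinal interlacing partial sums $e_1\le f_1\le e_2\le\cdots$. Finite sequences are padded with zeros. Then their classes are the row and column sums of a row- and column-finite matrix over $V$. To see this, refine each sequence, block by block, against the differences $e_1,\ f_1-e_1,\ e_2-f_1,\dots$. Then take a common refinement of the two resulting finite decompositions of each difference.

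*Proof of Theorem B.* Suppose the matrix $(c_{vv'})$ exists, and represent its entries by projections in $B=C^*(F)\otimes\mathbb K$. Let $\varphi$ be the isomorphism of stabilizations from Theorem A. As Hilbert $B$-modules,
$$\bigoplus_v\varphi(p_v)B\cong\bigoplus_{v,v'}c_{vv'}B\cong\bigoplus_{v'}p_{v'}B.$$
The compact operators on the two outer modules are the full hereditary subalgebras $\varphi(C^*(E)\otimes e_{11})$ and $C^*(F)\otimes e_{11}$ of $B$. The module isomorphism identifies them and acts as the identity on $\operatorname{Inv}(B)$. This gives an isomorphism $C^*(E)\to C^*(F)$ inducing $\alpha$.

Conversely, identify $C^*(E)$ and $C^*(F)$ by a given isomorphism. The partial sums of the two families of vertex projections are approximate units. A partial sum $e_1$ of the first family is nearly dominated by a partial sum $f_1$ of the second. After conjugating the second family by a unitary, $e_1\le f_1$. Next conjugate the rest of the first family, inside the corner of $1-e_1$, to arrange $f_1\le e_2$, and continue. The conjugations preserve all classes in $V$, so the observation gives the matrix. ∎

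*Proof of Theorem C.* We use the known comparison between $L_{\mathbb C}(E)$ and $C^*(E)$ [AMP, ABC, RT, ERRS2].

- The ideals of $L_{\mathbb C}(E)$ generated by idempotents correspond to $\mathcal L(C^*(E))$.
- Corresponding subquotients have the same monoid $V$ and the same preordered $K_0$.
- For each such subquotient, the comparison map $K_1^{\rm alg}\to K_1$ is surjective with divisible kernel, and it commutes with index maps.

Since $K_1$ is free, that kernel is the maximal divisible subgroup. Hence a ring isomorphism $M_\infty L_{\mathbb C}(E)\to M_\infty L_{\mathbb C}(F)$ induces an isomorphism $\alpha$ of invariants, and $\alpha_V$ is the map it induces on idempotents.

Morita equivalence yields such a ring isomorphism [AT, §9], so Theorem A gives the first assertion. If the rings themselves are isomorphic, the finite sums of vertices form two systems of local units in one ring, and these interlace. The observation and Theorem B give $C^*(E)\cong C^*(F)$. ∎

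## 6. Proof of Theorem D

The conditions are well known to be necessary. Suppose $B$ satisfies them. It suffices to treat stable $B$, because a unital C\*-algebra stably isomorphic to a unital graph algebra is a graph algebra [AGR].

We use these facts about real rank zero.

- It passes to hereditary subalgebras and quotients, and finite orthogonal families of projections lift [BP].
- $V(B)$ has refinement, $V(B/J)=V(B)/V(J)$, and separativity passes to extensions [AGOP].
- In a separative unital algebra of real rank zero, every $K_1$-class is represented by a unitary of the algebra [AGOR, Theorem 3.1].

The simple subquotients of $B$ are separative. So $B$ is separative and satisfies the conclusion of Lemma 2.2. Its ideal lattice is finite and distributive, so each ideal is a sum of local ideals.

### Step 1: the order on $K_0$

We claim that if $I$ is local, and $p\in I\setminus I^-$ and $q\in I^-$ are projections, then $q\precsim p$. We argue by induction on $I$.

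Removing from $p$ a subprojection that lies in $I^-$ leaves a projection outside $I^-$. By refinement we may therefore assume $q\in J$, where $J$ is maximal among the local ideals in $I^-$. Let $J_0$ be the sum of the other local ideals in $I^-$. Then $I/J_0$ has exactly one nontrivial ideal, namely $I^-/J_0\cong J/J^-$.

The projection $p$ is full in $I$. So $p(I^-/J_0)p$ is nonzero and is not a direct summand of $p(I/J_0)p$. It is therefore nonunital and contains arbitrarily many orthogonal nonzero projections. Lift $n+1$ of them to orthogonal projections $p_0,\dots,p_n\in pJp\setminus J^-$.

As $J/J^-$ is elementary or purely infinite, for large $n$ we have $q\precsim(p_1+\dots+p_n)\oplus q_0$ with $q_0\in J^-$. By induction $q_0\precsim p_0$. This proves the claim.

It follows that a class in $K_0(I)$ is positive whenever its image in $K_0(I/I^-)$ is the class of a nonzero projection. Hence:

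- if $I/I^-$ is Kirchberg, then $K_0(I)^+=K_0(I)$;
- if $I/I^-$ is elementary, then $K_0(I)^+$ consists of the classes of positive rank together with the image of $K_0(I^-)^+$.

The cone of any ideal is the sum of the images of the cones of its local subideals. So an isomorphism of unordered invariants preserves order as soon as it preserves the types of the simple subquotients and the positive generators of the elementary ones.

### Step 2: realizing the invariant

Following the range constructions of [EKTW, Be], we build a graph $E$ with finitely many vertices and $\operatorname{Inv}(C^*(E))\cong\operatorname{Inv}(B)$. It will satisfy Condition (K), and each infinite emitter will send either no edges or infinitely many to each vertex. The ideals of such a graph algebra correspond to saturated hereditary sets. Its K-groups and index maps are computed from $\partial$ restricted to the regular vertices [CET].

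We use induction on the number of ideals. Let $B_0$ be a maximal ideal and $I$ the smallest ideal not contained in it. Then $I$ is local and $I^-=I\cap B_0$. Let $E_0$ realize $\operatorname{Inv}(B_0)$, and let $H$ be the vertex set corresponding to $I^-$.

Choose finite sets $R\subseteq S$ and a matrix $d\colon\mathbb Z^R\to\mathbb Z^S$, with all entries negative, such that
$$\ker d\cong K_1(I/I^-),\qquad \operatorname{coker}d\cong K_0(I/I^-).$$
In the elementary case take $R=\emptyset$, and let $S$ be one point representing the positive generator. In the Kirchberg case the rank hypothesis gives a matrix $d_0$ with this kernel and cokernel and with no more columns than rows. Form $(-1)\oplus d_0$, add the first row to the other rows, and then add a large multiple of the first column to the other columns.

Lift $\mathbb Z^S\to K_0(I/I^-)$ to $\pi\colon\mathbb Z^S\to K_0(I)$. Then $\pi d$ takes values in the image of $K_0(I^-)$. Since $\ker d$ is a direct summand of $\mathbb Z^R$, there is $Y\colon\mathbb Z^R\to\mathbb Z^H$ with two properties: it lifts $\pi d$, and on $\ker d$ it represents the index map into $K_0(I^-)$, with the sign convention of [CET].

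For any $h\colon\mathbb Z^S\to\mathbb Z^H$, these properties survive replacing $(Y,\pi)$ by $(Y+hd,\ \pi+[h])$. So we may assume that all entries of $Y$ are positive.

Add the vertices $S$ to $E_0$. Give each $v\in R$ the finitely many edges for which $\partial v=dv-Yv$. Let each $v\in S\setminus R$ emit infinitely many edges to each vertex of $H$, and in the Kirchberg case also to each vertex of $S$.

The new saturated hereditary sets are the sets $S\cup H'$, where $H'\supseteq H$ is saturated and hereditary in $E_0$. They correspond to the ideals $I+J$ with $I^-\subseteq J\subseteq B_0$, which are all the ideals of $B$ not contained in $B_0$.

The map $\pi$ and the old isomorphisms define compatible maps from the new $K_0$-groups to the groups $K_0(I+J)$. They are isomorphisms by the five lemma, applied to
$$K_1(I/I^-)\to K_0(J)\to K_0(I+J)\to K_0(I/I^-)\to0.$$
They are order isomorphisms by Step 1, applied to both algebras.

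### Step 3: the isomorphism

Put $A=C^*(E)\otimes\mathbb K$, and let $\alpha\colon\operatorname{Inv}(A)\to\operatorname{Inv}(B)$ be the isomorphism from Step 2. We prove $A\cong B$, again by induction on the number of ideals.

The construction of the additive map $\alpha_V$, and the first part of Proposition 4.1, used only three properties of the stable algebra $B$: separativity, the conclusion of Lemma 2.2, and that $K_0(I)$ is the Grothendieck group of $V(I)$. All three hold here. So there is a homomorphism $\varphi\colon A\to B$ inducing $\alpha$. It is a $K_*$-isomorphism on simple subquotients, and hence on all subquotients by the five lemma.

Let $I$ be a minimal nonzero ideal of $A$, and put $I'=\alpha(I)$. By induction, $B/I'$ is a stable graph algebra. The map $A/I\to B/I'$ induced by $\varphi$ gives an isomorphism of invariants. Condition (4.1) is vacuous, since there are no cyclic components. By Theorem 4.4, this map is a limit of isomorphisms $\beta_n$ that act in the same way on ideals.

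Let $Q=A/(I+I^\perp)$ and $Q'=B/(I'+I'^\perp)$, where $\perp$ denotes the annihilator. Annihilators are determined by the ideal lattice, so $\varphi$ induces a map $\varphi_Q\colon Q\to Q'$. The Busby maps of $A$ and $B$ factor through injective maps
$$\tau\colon Q\to M(I)/I,\qquad \tau'\colon Q'\to M(I')/I'.$$
All algebras here are nuclear, and naturality gives $(\varphi|_I)_*[\tau]=\varphi_Q^*[\tau']$ in $KK^1(Q,I')$.

The algebra $Q$ satisfies the UCT and has finitely generated K-theory. So a class in $KK(Q,Q')$ is determined by its values on finitely many elements of K-theory with coefficients. For large $n$, the isomorphism $\beta\colon Q\to Q'$ induced by $\beta_n$ therefore has the same KK-class as $\varphi_Q$.

The class of $\varphi|_I$ is also the class of an isomorphism $I\to I'$. This is clear if $I\cong\mathbb K$, and otherwise it is the Kirchberg–Phillips theorem [R2, Theorem 8.4.1]. Identify $I$ with $I'$ by this isomorphism. Then $[\tau]=[\tau'\beta]$ in $\operatorname{Ext}(Q,I)$.

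If $Q=0$, both algebras are direct sums of the ideal and the quotient, and we are done. Otherwise $Q$ is stable, so the unitizations of $\tau$ and $\tau'\beta$ are still injective. Unital essential extensions of a separable nuclear algebra by $\mathbb K$ or by a stable Kirchberg algebra are unitally absorbing, by theorems of Voiculescu and Kirchberg (see [EK]). An extension with unitally absorbing unitization is absorbing [EK, §16; Ga].

So $\tau$ and $\tau'\beta$ are absorbing and have the same class. They are therefore conjugate by a unitary of $M(I)$. After identifying the quotients by $\beta_n$, the Busby maps of $A$ and $B$ are unitarily equivalent, and $A\cong B$. ∎

**Corollary 6.1** ([EGKRT, Conjecture 1.3]). *Let*
$$0\to C^*(E_1)\otimes\mathbb K\to X\to C^*(E_3)\to0$$
*be a unital extension, where $C^*(E_1)$ and $C^*(E_3)$ are unital with finitely many ideals. Then $X$ is a graph algebra if and only if the exponential map $K_0(C^*(E_3))\to K_1(C^*(E_1))$ vanishes.*

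*Proof.* Necessity follows from the injectivity in (G3). If the exponential map vanishes, then $X$ has real rank zero [BP]. It has finitely many ideals, and its simple subquotients are those of the ideal and of the quotient. Theorem D applies. ∎
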